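# Level raising and Haiman's conjecture on the isospectral commuting variety

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the isospectral commuting variety of $\mathfrak{gl}_n$ is normal and Gorenstein over every field, as conjectured by Haiman. We deduce the conjecture of Lachowska and Qi that the centre of the principal block of the small quantum group of $\mathfrak{sl}_n$ has the bigraded dimension of the diagonal coinvariants. The proof raises the level of a cusp form over $\mathbb F_p(t)$ at places whose norm tends $\ell$-adically to $1$.

## 1. Introduction

Let $C_n$ be the scheme of pairs of $n\times n$ matrices defined by $XY=YX$. Let $\mathfrak X'_n\subset C_n\times\mathbb A^{2n}$ be defined by the identity
$$\det(Z-aX-bY)=\prod_{i=1}^n(Z-ax_i-by_i)\tag{1}$$
in indeterminates $Z,a,b$. Over a field, the *isospectral commuting variety* is $\mathfrak X_n=(\mathfrak X'_n)_{\rm red}$. It parametrizes commuting pairs with an ordering of their joint eigenvalues. Haiman conjectured that it is Gorenstein [H1].

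**Theorem A.** *For every $n$ and over every field, $\mathfrak X_n$ is normal, Cohen–Macaulay and Gorenstein.*

Let $\mathsf z$ be the centre of the principal block of the small quantum group of $\mathfrak{sl}_n$, at a root of unity whose order is odd, larger than $n$ and prime to $n$. Let $\tilde{\mathcal N}$ be the cotangent bundle of the flag variety. Bezrukavnikov and Lachowska [BL] proved that
$$\mathsf z\cong\bigoplus_{i,j}\mathsf z^{i,j},\qquad \mathsf z^{i,j}=H^i(\tilde{\mathcal N},\Omega^j)_{(j-i)/2}.$$
The subscript is the weight for scaling the fibres, and we have used the symplectic form to replace polyvector fields by forms. Let $DR_n$ be the quotient of $\mathbb C[x_1,y_1,\dots,x_n,y_n]$ by the $S_n$-invariants without constant term. Its dimension is $(n+1)^{n-1}$ [H3]. Lachowska and Qi [LQ] conjectured the following.

**Theorem B.** *The group $SL_n$ acts trivially on $\mathsf z^{i,j}$, and $\mathsf z^{i,j}$ is dual to the component of $DR_n$ of bidegree $\big(\frac{j-i}2,\binom n2-\frac{i+j}2\big)$. In particular $\dim\mathsf z=(n+1)^{n-1}$.*

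On the way we obtain the Artin–Hochster conjecture with no condition on the characteristic.

**Theorem C.** *Over every field, the scheme $C_n$ is normal and Cohen–Macaulay.*

### Previous results

- Haiman's $n!$ theorem [H2] is Theorem A over $\mathbb C$ on the open set where $(X,Y)$ has a cyclic vector.
- Ginzburg [G] proved, over $\mathbb C$ and for every reductive Lie algebra, that the *normalization* of the isospectral variety is Gorenstein. Normality itself fails for $\mathfrak{sp}_6$, by an example of Haiman recalled in [G, §1.7].
- The recent preprint [NC] proves that commuting schemes of reductive groups are normal and Cohen–Macaulay in suitable characteristics. See also the earlier preprints [Ch, SXY]. I claim no priority for Theorem C in any characteristic covered by these works.
- Theorem B was checked in small rank in [LQ]. The lower bound $\dim\mathsf z\ge(n+1)^{n-1}$ follows from [BBSV, BAL].

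To my knowledge Theorem A is new in every characteristic, including zero, and so is Theorem B. The proof of Theorem A does not use [H2], [G] or [NC].

### Method

The congruence argument in §5 parallels the level-raising mechanism of Karnataki [K, §7.5], which goes back to Thorne [T]. One takes a lattice of automorphic forms and its dual, and proves that degenerate classes vanish modulo $\ell$ in both. The perfect pairing then forces congruences with forms ramified at a place satisfying the level-raising congruence.

In [K] the vanishing comes from $p$-adic uniformization and requires $\ell$ to be banal. We need the opposite case, where the place has norm $q\equiv1 \pmod \ell$ and trivial Frobenius. We work over a function field, where Whittaker expansions give the vanishing. The local deformation ring at such a place is given by $\Phi\Sigma\Phi^{-1}=\Sigma^q$, and it tends to the commuting scheme as $q\to1$. The forms of pro-$p$ Iwahori level tend to the isospectral variety.

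Several other ideas are borrowed. The passage from Ihara's lemma to $R=\mathbb T$ is that of Wiles and [CHT, §5], and §7 is Taylor–Wiles patching. Approximating the commuting scheme by the $q$-commuting scheme is also the approach of [NC]. Bao [B] combines patching with a $q$-expansion principle to prove that local deformation rings are Cohen–Macaulay. The form in §3 is of the rigid type studied by Gross and by Heinloth–Ngô–Yun.

## 2. Reduction to a local statement

Put $\delta=\prod_{i<j}(y_i-y_j)$.

**Lemma 2.1.** *Over an algebraically closed field the following hold.*

(a) *$C_n$ and $\mathfrak X_n$ are irreducible of dimension $n^2+n$. The coordinate ring of $\mathfrak X_n$ is that of $\mathfrak X'_n$ modulo $\delta$-power torsion.*

(b) *Both are smooth on an open set whose complement has codimension at least $2$. For $\mathfrak X_n$, this open set has trivial canonical bundle.*

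(c) *If $C_{n+1}$ is Cohen–Macaulay, so is $C_n$. The same holds for $\mathfrak X_{n+1}$ and $\mathfrak X_n$.*

*Proof.* (a) The irreducibility of $C_n$ is the theorem of Motzkin and Taussky. On $\mathfrak X'_n[1/\delta]$, the matrix $Y$ is locally conjugate to ${\rm diag}(y_i)$, and then $X$ is diagonal too. Put $b=1$ and $Z=y_i$ in (1). The coefficient of $a$ shows that the entries of $X$ are the $x_i$. Hence
$$\mathfrak X'_n[1/\delta]\cong GL_n/T\times\mathbb A^n\times\{\delta\ne0\},$$
which is smooth and irreducible. Its closure is $S_n$-stable and maps onto $C_n$. Since $S_n$ is transitive on the fibres of the finite map $\mathfrak X_n\to C_n$, this closure is all of $\mathfrak X_n$.

(b) Let $U_X$ and $U_Y$ be the loci where $X$, respectively $Y$, is a cyclic matrix. On $U_X$ we have $Y=\sum_{j<n}c_jX^j$ for unique $c_j$. So $U_X$ is $\mathfrak{gl}_n^{\rm cyc}\times\mathbb A^n$ in $C_n$, and it is $\tilde{\mathfrak{gl}}{}_n^{\rm cyc}\times\mathbb A^n$ in $\mathfrak X_n$, where $\tilde{\mathfrak{gl}}_n=GL_n\times^B\mathfrak b$. Both are smooth.

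The pairs in which $X$ has a given Jordan type with $j$ distinct eigenvalues form an irreducible set of dimension $n^2+j$. If $j\ge n-1$, then $X$ is cyclic or diagonalizable, and in the second case the general $Y$ is cyclic. So the complement of $U_X\cup U_Y$ has codimension at least $2$.

Let $dg$ be an invariant volume form on $GL_n/T$, and let $\Delta(x)$ be the Vandermonde determinant. The form $\Delta(x)\,dg\,dx$ extends to a volume form on $\tilde{\mathfrak{gl}}_n$, and $dx\,dy=\pm\Delta(x)\,dx\,dc$. Hence $dg\,dx\,dy$ is a volume form on $U_X$, and by symmetry on $U_Y$.

(c) Conjugation gives a smooth map
$$GL_{n+1}\times\{(X_1,x)\in\mathfrak{gl}_n\times\mathfrak{gl}_1:\det(x-X_1)\ne0\}\to\mathfrak{gl}_{n+1}.$$
The pullback of $C_{n+1}$ is an open subscheme of $GL_{n+1}\times C_n\times\mathbb A^2$ that surjects onto $C_n$. The pullback of $\mathfrak X_{n+1}$ is reduced. Its open and closed part where $x_{n+1}=x$ has the same description in terms of $\mathfrak X_n$. ∎

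By (b) and Serre's criterion, Theorems A and C reduce to the Cohen–Macaulay property. Both rings are graded, so it suffices to check this at the origin.

The property is unaffected by extension of the base field. Characteristic zero follows from positive characteristic: the schematic closure over $\mathbb Z$ is flat and has the expected fibre at almost all primes. By (c) it suffices to treat arbitrarily large $n$.

**From now until the end of §7**, fix a prime $\ell$, an odd prime $n\ne\ell$, and a prime $p\ne\ell$ with $p\equiv1\pmod n$. Put $\mathcal O=\mathbb Z_\ell[\mu_{pn}]$ and $k=\mathcal O/\ell$. A bar denotes reduction modulo $\ell$.

For matrices of variables $\Phi,\Sigma$, define
$$A_q=k[[\Phi-1,\Sigma-1]]/(\det\Phi-1,\ \det\Sigma-1,\ \Phi\Sigma\Phi^{-1}-\Sigma^q),\qquad A=A_1.$$
Let $A'$ be the quotient of $A[[x_i-1,y_i-1]]$ by the identity (1) for $(\Phi,\Sigma)$. It is finite over $A$. Since $\ell\nmid n$, the substitution $1+X=(1+s_1)\Phi$, $1+Y=(1+s_2)\Sigma$ gives
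$$\hat{\mathcal O}_{C_n,0}\cong A[[s_1,s_2]],\qquad \hat{\mathcal O}_{\mathfrak X'_n,0}\cong A'[[s_1,s_2]].\tag{2}$$

Let $(\Lambda,\mathfrak n)$ be the completed local ring at $(Z-1)^n$ of the space of characteristic polynomials of $SL_{n,k}$. Let $(\Lambda',\mathfrak n')$ be $k[[y_i-1]]/(\prod y_i-1)$. Both are power series rings in $n-1$ variables. The characteristic polynomial of $\Sigma$ makes $A_q$ a $\Lambda$-algebra. The ring $A'$ is a $\Lambda'$-algebra, and $\mathfrak nA'\subset\mathfrak n'A'$.

Call $q$ **$m$-close** if $q-1$ is divisible by a power of $\ell$ that is at least $nm$. By Cayley–Hamilton, $(\Sigma-1)^{nm}\equiv0\pmod{\mathfrak n^m}$. Hence
$$A_q/\mathfrak n^m=A/\mathfrak n^m\quad\text{if $q$ is $m$-close.}\tag{3}$$

## 3. A rigid cusp form

Let $L=\mathbb F_p(s)$ and $F=\mathbb F_p(t)$, where $t=(s^p-s)^n$. The extension $L/F$ is Galois with group
$$H=\{s\mapsto as+b\}=\mathbb F_p\rtimes\mu_n,$$
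whose order is prime to $\ell$. It is totally ramified at $\infty$, has decomposition and inertia group $\mu_n$ at $0$, and is unramified elsewhere.

Fix a nontrivial character $\psi_\circ:\mathbb F_p\to\mathcal O^\times$, and put $\rho_0={\rm Ind}_{\mathbb F_p}^H\psi_\circ$. Since $n$ is odd, $\rho_0$ takes values in $SL_n(\mathcal O)$. We use three properties.

- **(H1)** $\bar\rho_0$ is absolutely irreducible. So $\rho_0(H)$ spans $M_n(\mathcal O)$, and $\mathfrak{sl}_n(k)^H=0$.
- **(H2)** For $h\ne1$, the matrix $\bar\rho_0(h)$ has distinct eigenvalues. They are the $\psi_\circ(ab)$, $a\in\mu_n$, if $h$ is translation by $b$, and the $n$-th roots of unity otherwise.
- **(H3)** In every nonzero $\mathbb F_\ell[H]$-module some $h\neq1$ fixes a nonzero vector. Indeed, over $\bar{\mathbb F}_\ell$ an irreducible module is either trivial on $\mathbb F_p$ or restricts to the regular representation of $\mu_n$.

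Let $G=PGL_n$, with upper triangular Borel subgroup $B=TN$ and longest Weyl element $w_0$. Let $P\subset G$ be the group of matrices with last row $(0,\dots,0,1)$. At a place $w$ of $F$, write $\mathfrak o_w,\varpi_w,k_w,q_w$ for the integers, a uniformizer, the residue field and its order. Let
$$K_w=G(\mathfrak o_w)\supset I_w\supset I_w^+\supset K_w^+$$
be the preimages of $G(k_w)$, $B(k_w)$, $N(k_w)$ and $1$. Define a character of $I_w^+$ by $\psi_w(j)=\psi_\circ({\rm tr}\sum_i\bar j_{i,i+1})$. Let $e_w$ be the corresponding idempotent, which is defined over $\mathcal O$ because $I_w^+$ is pro-$p$. Put $e_S=\prod_{w\in S}e_w$.

We use Lafforgue's theorem [L, VI.9 and VII.5]. Cuspidal representations $\pi$ of $G(\mathbb A_F)$ correspond bijectively to irreducible, almost everywhere unramified representations $\rho_\pi:{\rm Gal}_F\to SL_n(\bar{\mathbb Q}_\ell)$, compatibly with the local correspondence at every place.

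Let $\pi^0$ correspond to $\rho_0$. At $0$ it contains a character $\theta=(\theta_1,\dots,\theta_n)$ of $I_0$, where the $\theta_i$ are the distinct characters of $\mathbb F_p^\times$ of order dividing $n$.

At $\infty$, $\rho_0$ is irreducible. It is induced from a character of Swan conductor $1$ along a tame totally ramified extension, so it has Swan conductor $1$. By [BH1, §2.1], $\pi^0_\infty$ contains a character $\chi$ of $I_\infty^+$ that is nontrivial on all $n$ simple affine root groups. After conjugating by $T(\mathbb F_p)$, we may assume $\chi=\psi_\infty$ on $I_\infty^+\cap P$.

Let $S$ be a finite set of places not containing $0$ or $\infty$. For $R=\mathcal O$ or $k$, let $\mathcal A_S(R)$ be the space of smooth functions $G(F)\backslash G(\mathbb A_F)\to R$ that

- transform by $\theta$ under $I_0$ and by $\chi$ under $I_\infty^+$;
- are $K_w$-invariant for $w\notin S\cup\{0,\infty\}$.

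It is a representation of $G(F_S)$. Define $\mathcal A'_S$ in the same way using $\theta^{-1}$ and $\chi^{-1}$.

**Lemma 3.1.** *Let $\xi:J\to\mathcal O^\times$ be a smooth character of a compact open subgroup of $G(F_S)$.*

(a) *The eigenspace $\mathcal A_S(\mathcal O)^{J,\xi}$ is finite free, consists of cusp forms, and has reduction $\mathcal A_S(k)^{J,\xi}$.*

(b) *The Petersson pairing of this space with $\mathcal A'_S(\mathcal O)^{J,\xi^{-1}}$ is perfect, if the full level group has volume $1$.*

(c) *$\mathcal A_S(\mathcal O)^{K_S^+}$ is a projective $\mathcal O[K_S/K_S^+]$-module.*

*Proof.* Let $U$ be the unipotent radical of a standard maximal parabolic. The gradients of the simple affine roots form an $n$-cycle. So every Weyl conjugate of $U(F_\infty)$ contains a simple affine root group, on which $\chi$ is nontrivial. Since $G(F_\infty)=\bigcup_{\sigma\in S_n} B(F_\infty)\sigma I_\infty^+$, all constant terms vanish.

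The stabilizer in $G(F)$ of a coset of the level group is finite and embeds in a conjugate of $I_\infty^+$. So it is a $p$-group, and a character of it is trivial if and only if it is trivial modulo $\ell$. Over both $\mathcal O$ and $k$, our functions are therefore freely specified on the same double cosets, namely those where the level character is trivial on the stabilizer. There are finitely many of these, by Harder's theorem that cusp forms of fixed level form a finite-dimensional space. This proves (a).

In the resulting bases the pairing is diagonal, with powers of $p$ as entries. This proves (b).

For (c), decompose according to double cosets at level $K_S$. Each summand is cut out of the regular representation by averaging over a $p$-group. ∎

Let $\mathcal H^S$ be the $\mathcal O$-algebra generated by the standard Hecke operators outside $S\cup\{0,\infty\}$. Let $\lambda:\mathcal H^S\to\mathcal O$ give the eigenvalues of $\pi^0$, and let $\mathfrak m=\ker\bar\lambda$. No square roots of $q_w$ occur, since $n$ is odd. Put
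$$V_S=\mathcal A_S(k)[\mathfrak m],\qquad M_S=\mathcal A_S(\mathcal O)^{K_S^+}_{\mathfrak m},\qquad \mathbb T_S={\rm im}(\mathcal H^S\to{\rm End}\,M_S).$$
The ring $\mathbb T_S$ is local, reduced, and finite flat over $\mathcal O$.

## 4. Ihara's lemma

We need two facts about Whittaker functions with values in $k$.

**(W1)** *A spherical Whittaker function for an unramified generic character is zero if it is a Hecke eigenfunction and vanishes at $1$.*

This is Shintani's recursion. It is the Pieri rule up to powers of $q$, so it determines all values from the value at $1$ whenever $p$ is invertible.

**(W2)** *Let $\psi$ be a generic character of $N(F_w)$ that agrees with $\psi_w$ on $N(\mathfrak o_w)$. Let $W:P(F_w)\to k$ transform by $\psi$ on the left under $N(F_w)$, and by $\psi_w$ on the right under $I_w^+\cap P$. If $W(1)=0$, then $W=0$.*

To prove this, suppose $W(g)\ne0$ with $g\in GL_{n-1}(F_w)$. Move the unipotent element with last column $u\in\mathfrak o_w^{n-1}$ across $g$. This gives $\psi((gu)_{n-1})=\psi(u_{n-1})$ for all such $u$. So the last row of $g$ is congruent to $(0,\dots,0,1)$ modulo $\varpi_w$. After right multiplication by an element of $1+\varpi_wM_{n-1}(\mathfrak o_w)$, the element $g$ lies in the corresponding subgroup $P$ of $GL_{n-1}$. Now use induction on $n$.

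**Proposition 4.1.** *There are a generic character $\psi$ of $N(F_S)$, agreeing with each $\psi_w$ on $N(\mathfrak o_w)$, and a linear form $c:\mathcal A_S(\mathcal O)\to\mathcal O$ satisfying $c(uf)=\psi(u)c(f)$, with the following property.*

*Let $S'\subset S$ and $f\in e_{S\smallsetminus S'}V_S$. If $c(gf)=0$ for all $g\in G(F_{S'})$, then $f=0$. In particular $\dim_k e_SV_S\le1$.*

*Proof.* We follow Piatetski-Shapiro's proof of strong multiplicity one.

First, the operator $\epsilon=e_0w_0$ at the place $0$ is injective on $\mathcal A_S(k)$. To see this, consider $\mathcal I={\rm Ind}_{B(\mathbb F_p)}^{G(\mathbb F_p)}\bar\theta$. Taking the generalized $\bar\theta$-eigenspace in the $N(\mathbb F_p)$-invariants is an exact functor. Its value on $\mathcal I$ is a line, since the $\bar\theta_i$ are distinct. By Frobenius reciprocity it is nonzero on each nonzero submodule and each nonzero quotient. So $\mathcal I$ is irreducible, and any nonzero $f$ generates a copy of it under $K_0$. In $\mathcal I$, the $N(\mathbb F_p)$-translates of $w_0f$ have disjoint supports. Hence $\epsilon f\ne0$.

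Put $\tilde S=S\cup\{0,\infty\}$. Fix a generic character $\Psi$ of $N(F)\backslash N(\mathbb A_F)$. Choose a diagonal $d\in P(\mathbb A_F)$ such that $\psi(u)=\Psi(dud^{-1})$ is unramified outside $\tilde S$ and agrees with $\psi_w$ on $N(\mathfrak o_w)$ for $w\in\tilde S$.

The $\Psi$-Whittaker function $W_\phi$ of an $\mathcal O$-valued cusp form $\phi$ is $\mathcal O$-valued, since its definition involves only $p$-power denominators. The expansion
$$\phi(g)=\sum_{\gamma\in N(F)\backslash P(F)}W_\phi(\gamma g)$$
is a finite sum, so it remains valid modulo $\ell$. Define $c(f)=W_{\epsilon f}(d)$.

Let $f$ be as in the statement, and put $W(g)=W_{\epsilon f}(dg)$. By hypothesis $W$ vanishes on $G(F_{S'})$. Apply (W2) at each place of $\tilde S\smallsetminus S'$, and (W1) at the places outside $\tilde S$. We find that $W$ vanishes on $P(F_{\tilde S})G(\mathbb A_F^{\tilde S})$.

By the expansion, $\epsilon f$ vanishes on $G(\mathbb A_F^{\tilde S})$. Since $G(F)$ is dense in $G(F_{\tilde S})$, we get $\epsilon f=0$, and so $f=0$. ∎

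The same proof applies to $\mathcal A'_S$, with all characters inverted and $\pi^0$ replaced by its contragredient.

## 5. Raising the level

Let $L_S$ be the maximal pro-$\ell$ extension of $L$ that is unramified outside $S$ and completely split at the place above $\infty$. Put $\Pi_S={\rm Gal}(L_S/L)$. A fixed decomposition group at $\infty$ gives
$$\Gamma_S:={\rm Gal}(L_S/F)=\Pi_S\rtimes H.$$
For $w\in S$, choose a tame inertia generator $\sigma_w$ and a Frobenius lift $\phi_w$, so that $\phi_w\sigma_w\phi_w^{-1}=\sigma_w^{q_w}$.

The rational field $L$ has no nontrivial unramified extension that splits at $\infty$. So the $H$-conjugates of the $\sigma_w$ generate the Frattini quotient of $\Pi_S$, and hence generate $\Pi_S$.

Let $R_S$ represent the lifts $\rho$ of $\bar\rho_0|_{\Gamma_S}$ to $SL_n$ with $\rho|_H=\rho_0$. Sending $\Sigma_w$ to $\rho(\sigma_w)$ makes $R_S$ a quotient of
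$$\mathcal P_S=\mathcal O[[\Sigma_w-1:w\in S]]/(\det\Sigma_w-1).$$
Choose lifts $\Phi_w\in SL_n(\mathcal P_S)$ of the matrices $\rho(\phi_w)$, and put
$$\tilde R_S=\mathcal P_S/(\Phi_w\Sigma_w\Phi_w^{-1}-\Sigma_w^{q_w}:w\in S).$$

**Lemma 5.1.** *There is a surjection $R_S\to\mathbb T_S$ that induces $\rho_\pi$ for every $\pi$ contributing to $M_S$.*

*Proof.* By Chebotarev's theorem and (H1), each $\rho_\pi$ is a lift of $\bar\rho_0$.

Inertia at $\infty$ surjects onto $H$. So $H^0$ and, by local duality, $H^2$ of $F_\infty$ with coefficients in $\mathfrak{sl}_n(k)$ vanish. The Euler characteristic is zero, so $H^1$ vanishes too. We may therefore conjugate $\rho_\pi$ so that it equals $\rho_0$ on the decomposition group at $\infty$.

At $0$, the representation $\pi$ contains $\theta$, and the $\theta_i$ are distinct. So inertia acts by $\bigoplus\theta_i$, through a group of order $n$. Thus $\rho_\pi$ factors through $\Gamma_S$.

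By (H1), the entries of $\rho_\pi(g)$ are fixed $\mathcal O$-linear combinations of the traces of the $\rho_\pi(gh)$, $h\in H$. By Chebotarev's theorem, $\prod_\pi\rho_\pi$ therefore has entries in $\mathbb T_S$. These entries generate $\mathbb T_S$, because the Hecke operators are, up to units, coefficients of characteristic polynomials of Frobenius elements. ∎

**Theorem 5.2.** *The surjections $\tilde R_S\to R_S\to\mathbb T_S$ are isomorphisms. The $\mathcal O$-dual $(e_SM_S)^*$ is free of rank one over $\mathbb T_S$.*

*Proof.* For $w\in S$, let $\alpha_1,\dots,\alpha_n\in\mu_{pn}$ be the eigenvalues of $\rho_0(\phi_w)$. Put
$$D_w=\det\big(q_w-{\rm Ad}\,\rho_0(\phi_w)\mid\mathfrak{sl}_n\big)=(q_w-1)^{n-1}\prod_{i\ne j}(q_w-\alpha_i/\alpha_j),$$
and let $D=\prod_{w\in S} D_w\ne0$. We write $\sim$ for equality up to a unit of $\mathcal O$.

*Step 1: the old forms stay primitive.* Let $f_0\in\mathcal A_\emptyset(\mathcal O)$ be a primitive eigenform in $\pi^0$. Put
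$$b=\big({\rm diag}(\varpi_w^{n-1},\dots,\varpi_w,1)\big)_{w\in S},\qquad f=e_Sbf_0.$$
The function $g\mapsto c(bgf_0)$ on $G(F_S)$ is a spherical Whittaker eigenfunction for an unramified character. By (W1) and Proposition 4.1, $c(bf_0)$ is a unit.

The vector $bf_0$ is fixed by the lower triangular part of each $I_w^+$. So $e_w$ acts on it by a twisted average over $N(\mathfrak o_w)$, and $c(f)=c(bf_0)$. Thus $f$ is primitive. The same construction in $\mathcal A'_S$ gives $f_0'$ and a primitive $f'$.

*Step 2: $D$ divides $\langle f,f'\rangle$.* Fix $w\in S$ and drop it from the notation. The local component of $\pi^0$ is an irreducible unramified principal series. Let $\varphi_0$ be its spherical vector with $\varphi_0(1)=1$.

By the Bruhat decomposition, the image of $e$ is spanned by the function $\varphi_\psi$ supported on $Bw_0I^+$ with $\varphi_\psi(w_0)=1$. The Jacquet integral of $\varphi_\psi$ is $1$. As in Step 1, the Jacquet integrals of $eb\varphi_0$ and $b\varphi_0$ agree. The Casselman–Shalika formula therefore gives
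$$eb\varphi_0\sim\prod_{i<j}(1-q^{-1}\alpha_i/\alpha_j)\cdot\varphi_\psi .$$
The contragredient contributes the corresponding product over $i>j$.

The invariant pairing is integration over $K$. It pairs the spherical vectors to $1$, and it pairs $\varphi_\psi$ with its counterpart to $q^{n(n-1)/2}/[K:I]$. Giving $I^+$ volume $1$ multiplies the Petersson pairing by $[K:I^+]=[K:I](q-1)^{n-1}$. The product of all these factors is $\sim D_w$. By uniqueness of invariant pairings,
$$\langle f,f'\rangle\sim D\,\langle f_0,f_0'\rangle\in D\mathcal O,$$
where both pairings are normalized as in Lemma 3.1(b).

*Step 3: congruences.* Let $\mathbb T$ be the image of $\mathbb T_S$ in ${\rm End}(e_SM_S)$, and put $\eta=\lambda({\rm Ann}_{\mathbb T}\ker\lambda)$. Since $\mathbb T$ is reduced, $\eta\ne0$. By Proposition 4.1, the $\lambda$-eigenspace of $e_SM_S$ is $\mathcal Of$.

The pairing is perfect and $f'$ is primitive, so there is a form $h$ with $\langle h,f'\rangle=1$. Projecting to the $\mathfrak m$-part, we may take $h\in e_SM_S$. If $\tau\in{\rm Ann}_{\mathbb T}\ker\lambda$, then $\tau h\in\mathcal Of$. Hence
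$$\lambda(\tau)=\langle\tau h,f'\rangle\in D\mathcal O .$$
So $\eta\subset D\mathcal O$.

*Step 4: comparison.* The kernel $\wp$ of $\tilde R_S\to\mathbb T\xrightarrow{\lambda}\mathcal O$ is generated by the entries of the $\Sigma_w-1$. The linear part of the relation at $w$ is ${\rm Ad}\,\rho_0(\phi_w)-q_w$. Hence
$${\rm length}\,\wp/\wp^2={\rm length}\,\mathcal O/D\le{\rm length}\,\mathcal O/\eta<\infty .$$
The Wiles–Lenstra criterion [DRS, Criterion I] says that a surjection from a complete Noetherian local $\mathcal O$-algebra onto a finite flat augmented one is an isomorphism when this inequality holds. So $\tilde R_S=R_S=\mathbb T_S=\mathbb T$.

Finally, $(e_SM_S)^*/\mathfrak m$ is dual to $e_SV_S$. So $(e_SM_S)^*$ is cyclic, and it is faithful over $\mathbb T$. ∎

## 6. Cyclicity and flatness

Let $S=\{v\}\sqcup Q$, where $v$ splits completely in $L$. The matrices $\Phi=\rho(\phi_v)$ and $\Sigma=\rho(\sigma_v)$ make $\bar R_S=\bar{\mathbb T}_S$ an $A_{q_v}$-algebra. Put
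$$E_S=\big(e_QM_S^{I_v^+}\big)^* .$$
This module is nonzero, because $\pi^0$ contributes to it.

Recall that $T(F_v)/(T\cap I_v^+)$ acts on $I_v^+$-invariants through the Bernstein subalgebra of the Hecke algebra, which is defined over $\mathcal O$. Over a field of characteristic different from $p$, the projection $V^{I_v^+}\to r_B(V)^{T\cap I_v^+}$ to the normalized Jacquet module is an equivariant isomorphism [V].

Local class field theory sends $\phi_v$ and $\sigma_v$ to elements of $F_v^\times/(1+\varpi_v\mathfrak o_v)$. Let $x_i$ and $y_i$ be the operators on $E_S$ obtained by placing these elements in the $i$-th diagonal entry.

**Proposition 6.1.** *The identity (1) for $(\Phi,\Sigma,x,y)$ holds on $E_S$, and $E_S$ is a cyclic $\mathbb T_S[x,y]$-module.*

*Proof.* We may check (1) on $\pi_v^{I_v^+}$ for each contributing $\pi$. Such a $\pi_v$ has supercuspidal support consisting of tame characters $\chi_1,\dots,\chi_n$, and its parameter has semisimplification $\bigoplus\chi_i$. So the left side of (1) is $\prod(Z-a\chi_i(\phi_v)-b\chi_i(\sigma_v))$. The coefficients of the right side are $S_n$-invariant, so they lie in the Bernstein centre and act by the same scalars.

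In particular, $x_i-1$ and $y_i-1$ act topologically nilpotently. By Nakayama's lemma, it remains to show that $E_S/(\mathfrak m,x_i-1,y_i-1)$ has dimension at most $1$. Put $V=e_QV_S$. The dual of this quotient is
$${\rm Hom}_{T(F_v)}(1,r_BV)={\rm Hom}_{G(F_v)}(i_{\bar B}1,V),$$
by second adjointness, which holds for $GL_n$ over $k$ [D]. Here $i_{\bar B}$ is normalized induction from the opposite Borel subgroup.

By Proposition 4.1, composing with $c$ embeds this space in the space of Whittaker functionals on the principal series $i_{\bar B}1$. That space is one-dimensional, since only the open Bruhat cell contributes. ∎

We next need a fact about finite groups. Fix norm-compatible generators $\zeta_j$ of the groups $\mathbb F_{q^j}^\times$. A cuspidal $\bar{\mathbb Q}_\ell$-representation of $GL_j(\mathbb F_q)$ corresponds to an orbit of regular characters $\xi$ of $\mathbb F_{q^j}^\times$, and hence to the set $\{\xi(\zeta_j)^{q^i}\}$. For an irreducible representation $\tau$ of $GL_n(\mathbb F_q)$, let $s(\tau)$ be the multiset union of these sets over its cuspidal support.

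Let $\mathcal Z=\mathcal O[y_1^{\pm1},\dots,y_n^{\pm1}]^{S_n}$ act on $\tau$-isotypic vectors by evaluation at $s(\tau)$. We use two known results.

**(F1)** If $\pi_w$ is irreducible and $\tau$ occurs in $\pi_w^{K_w^+}$, then $\sigma_w$ has eigenvalues $s(\tau)$ on the parameter of $\pi_w$, for the generators $\zeta_j$ determined by $\sigma_w$. This is the depth-zero local correspondence [BH2].

**(F2)** The endomorphism ring of the Gelfand–Graev module of $GL_n(\mathbb F_q)$ over $\mathcal O$ is the image of $\mathcal Z$. This holds for all $n$ and all $\ell\ne p$. It is due to Helm and Moss; see [LS, Main Theorem and §1].

**Lemma 6.2.** *Let $e$ be the idempotent of a generic character of $N(\mathbb F_q)$. The lattice $Y=e\,\mathcal O[G(\mathbb F_q)]$ is $\mathcal Z$-stable. If $q$ is $m$-close, then $Y\otimes_{\mathcal Z}\Lambda/\mathfrak n^m$ is free over $\Lambda/\mathfrak n^m$.*

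*Proof.* Let $\mathfrak a=\ker(\mathcal Z\to\Lambda/\mathfrak n^m)$. The element $\prod y_i$ acts as a generator of the centre of $GL_n(\mathbb F_q)$, and $\prod y_i-1\in\mathfrak a$. So we may replace $G$ by $GL_n$.

Every nonzero $k[P(\mathbb F_q)]$-module contains an eigenvector for $N(\mathbb F_q)$. Indeed, the unipotent group of the last column has a nonzero eigenspace for either the trivial or the standard character. This eigenspace is stable under the subgroup $P$ of $GL_{n-1}$, and we use induction.

It follows that the modules induced from characters of $N(\mathbb F_q)$ form a projective generator over $\mathcal O$. Each is the Harish-Chandra induction of the Gelfand–Graev module $\Gamma_M$ of a standard Levi subgroup $M$. By the Bruhat decomposition, applying $e$ to it gives ${\rm End}(\Gamma_M)$, compatibly with the action of $\mathcal Z$.

By (F2), ${\rm End}(\Gamma_M)=\mathcal Z_M/J_M$. Here $\mathcal Z_M=\mathcal O[y^{\pm1}]^{W_M}$, and $J_M$ is the ideal of functions vanishing at the parameters of all irreducible representations of $M(\mathbb F_q)$. Thus $Y$ is $\mathcal Z$-stable and is a direct summand of a sum of modules $\mathcal Z_M/J_M$.

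An element of $J_M$ vanishes on $\mu_{q-1}^n$, so it lies in the ideal $(y_i^{q-1}-1)$ of $\mathcal O[y^{\pm1}]$. Modulo $\mathfrak a$ we have $\ell=0$ and $(y_i-1)^{nm}=0$. So this ideal lies in $\mathfrak a\mathcal O[y^{\pm1}]$ when $q$ is $m$-close.

The ring $\mathcal O[y^{\pm1}]$ is finite free over both $\mathcal Z_M$ and $\mathcal Z$. Hence $J_M\subset\mathfrak a\mathcal Z_M$, and $\mathcal Z_M/\mathfrak a$ is free over the local ring $\mathcal Z/\mathfrak a$. ∎

Let $(\Lambda_Q,\mathfrak n_Q)$ be the completed tensor product of copies of $\Lambda$ indexed by $Q$. It maps to $\bar R_S$ by the characteristic polynomials of the $\rho(\sigma_w)$.

**Proposition 6.3.** *Suppose $q_v$ is $m$-close and $q_w$ is $j$-close for all $w\in Q$. Then:*

(a) *$\bar R_S/(\mathfrak n^m,\mathfrak n_Q^j)$ is free over $\Lambda/\mathfrak n^m\otimes\Lambda_Q/\mathfrak n_Q^j$;*

(b) *$\bar E_S/(\mathfrak n'^m,\mathfrak n_Q^j)$ is free over $\Lambda'/\mathfrak n'^m\otimes\Lambda_Q/\mathfrak n_Q^j$.*

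*Proof.* By Lemma 3.1(c), $M_S^*$ is a summand of a sum of copies of $\bigotimes_{w\in S}\mathcal O[G(k_w)]$. By (F1), the Galois action of $\mathcal Z$ at $w$ agrees with the action defined above. Passing to the dual only inverts the generators $\zeta_j$ and the generic character.

Since $R_S\cong(e_SM_S)^*$, part (a) follows from Lemma 6.2 at each place.

For (b), use Lemma 6.2 at the places of $Q$. At $v$, the module $\mathcal O[N(k_v)\backslash G(k_v)]$ is free over
$$\mathcal O[T(k_v)]=\mathcal O[y^{\pm1}]/\big(y_i^{q_v-1}-1,\ \textstyle\prod y_i-1\big),$$
and $\Lambda'/\mathfrak n'^m$ is a quotient of this ring. ∎

## 7. Letting $q$ tend to $1$

Put $r=pn+1$. Let $z$ be a list of $r(n-1)-(n^2-1)$ variables.

**Lemma 7.1.** *Fix $v$ split completely in $L$ with $q_v\equiv1\pmod\ell$. For every $j$ there is a set $Q$ of $r$ places with $j$-close norms such that, for $S=\{v\}\sqcup Q$:*

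(a) *there is a surjection of $A_{q_v}$-algebras $A_{q_v}[[z]]\to\bar R_S$ whose kernel lies in the $j$-th power of the maximal ideal;*

(b) *the length of $\bar R_S/\mathfrak n_Q$ is bounded independently of $j$.*

*Proof.* Fix a power $\ell^\beta\ge nj$. We only use places $w$ with $q_w\equiv1\pmod{\ell^\beta}$ and with nontrivial Frobenius in $H$.

*Choice of $Q$.* Let $\mathcal E$ be the group of elements of $L^\times$ that are units away from $v$ and $\infty$, modulo $\ell$-th powers. It has dimension at most $r$. Since $\mathbb F_p[s]$ is a principal ideal domain, class field theory gives an exact sequence
$$\mathcal E\to\prod_{u\mid v}L_u^\times/\ell\ \times\prod_{u\mid Q}k_u^\times/\ell\to\Pi_S^{\rm ab}/\ell\to0 .$$
Let $\mathcal E_Q$ be the kernel of the map from $\mathcal E$ to the second product. We claim that $Q$ can be chosen so that $H$ acts trivially on $\mathcal E_Q$.

Start with $Q$ empty, and suppose $\mathcal E_Q$ contains a nontrivial simple submodule $W$. The valuations above $v$ are injective on $W$, since their kernel comes from $\mathbb F_p^\times$. By Kummer theory, the Galois group of $L(\mu_{\ell^\beta},W^{1/\ell})$ over $F(\mu_{\ell^\beta})$ is ${\rm Hom}(W,\mu_\ell)\rtimes H$.

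By (H3), some $h\ne1$ fixes a nontrivial $\xi\in{\rm Hom}(W,\mu_\ell)$. Choose a new place $w$ with Frobenius $\xi h$. A place $u$ of $L$ above $w$ then has Frobenius $\xi^{{\rm ord}(h)}\ne1$. So some element of $W$ is not an $\ell$-th power in $k_u$, and adding $w$ to $Q$ shrinks $\mathcal E_Q$. The claim follows after at most $r$ steps. Add further places to make $|Q|=r$.

The algebra $\mathbb F_\ell[H]$ is semisimple and $\mathfrak{sl}_n(k)^H=0$. So the restriction map
$${\rm Hom}_H(\Pi_S,\mathfrak{sl}_n(k))\to{\rm Hom}(F_v^\times,\mathfrak{sl}_n(k))=\mathfrak{sl}_n(k)^2\tag{4}$$
is surjective. Its source is the tangent space of $\bar R_S$, and the map is the derivative of $(\rho(\phi_v),\rho(\sigma_v))$.

*Proof of (a).* Use the presentation $R_S=\tilde R_S$. For $w\in Q$, property (H2) lets us diagonalize $\Phi_w$ over $\bar{\mathcal P}_S$. Write $\Sigma_w$ in an eigenbasis, with diagonal entries $\gamma_{w,i}$.

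The off-diagonal entries of these $\Sigma_w$ form part of a regular system of parameters. Let $\mathfrak b$ be the ideal they generate. Modulo $\mathfrak b$ times the maximal ideal, the $(i,i')$ entry of the relation at $w$ is $(\alpha_i/\alpha_{i'}-1)(\Sigma_w)_{ii'}$ for $i\neq i'$. By Nakayama's lemma these entries generate $\mathfrak b$. Therefore
$$\bar R_S=(\bar{\mathcal P}_S/\mathfrak b)\big/\big(\Phi_v\Sigma_v\Phi_v^{-1}-\Sigma_v^{q_v},\ \gamma_{w,i}^{q_w-1}-1\big).$$

The ring $\bar{\mathcal P}_S/\mathfrak b$ is regular of dimension $n^2-1+r(n-1)$. By (4), the pair $(\Phi_v,\Sigma_v)$ makes it a power series ring, in the variables $z$, over the completed local ring of $SL_n^2$ at the identity. Each $\gamma_{w,i}^{q_w-1}-1$ lies in the $\ell^\beta$-th power of the maximal ideal. This proves (a).

*Proof of (b).* We have $\bar R_S/(\gamma_{w,i}-1)=\bar R_{\{v\}}$, which is finite by Theorem 5.2. Also $(\gamma_{w,i}-1)^n\in\mathfrak n_Q\bar R_S$. So the length is at most $n^{nr}\dim_k\bar R_{\{v\}}$. ∎

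**Lemma 7.2.** *Let $\mathcal D$ and $(\mathcal B,\mathfrak r)$ be complete Noetherian local $k$-algebras with residue field $k$. Suppose that for every $j$ some nonzero quotient $\mathcal D_j$ of $\mathcal D$ is a free $\mathcal B/\mathfrak r^j$-algebra, with rank bounded independently of $j$.*

*Then some nonzero quotient $\mathcal D_\infty$ of $\mathcal D$ is a finite free $\mathcal B$-algebra. Moreover, for each $i$ there are infinitely many $j$ with $\mathcal D_\infty/\mathfrak r^i=\mathcal D_j/\mathfrak r^i$, both as quotients of $\mathcal D$ and as $\mathcal B$-algebras.*

*Proof.* For fixed $i$, the rings $\mathcal D_j/\mathfrak r^i$ have bounded length. Since $k$ is finite, there are finitely many possibilities for such a quotient together with its $\mathcal B$-structure. A diagonal argument gives a compatible system. Take its inverse limit. ∎

### Proof of Theorem C

Fix $m$. By Chebotarev's theorem, choose $v$ split completely in $L$ with $q_v$ $m$-close. For each $j$, let $S_j$ be given by Lemma 7.1. Identify all the rings $\Lambda_Q$ with one power series ring in $r(n-1)$ variables.

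Apply Lemma 7.2 with
$$\mathcal D=(A/\mathfrak n^m)[[z]],\qquad \mathcal B=\Lambda/\mathfrak n^m\,\hat\otimes\,\Lambda_Q,\qquad \mathcal D_j=\bar R_{S_j}/(\mathfrak n^m,\mathfrak r^j).$$
Its hypotheses hold by (3), Proposition 6.3(a) and Lemma 7.1. For $j\ge i$, the kernel of $\mathcal D\to\mathcal D_j/\mathfrak r^i$ lies in the $i$-th power of the maximal ideal. So $\mathcal D_\infty=\mathcal D$. The resulting $\Lambda$-structure is the natural one, since this is so at each finite level.

Thus $A/\mathfrak n^m$ is flat over $\Lambda/\mathfrak n^m$, and $(A/\mathfrak n)[[z]]$ is Cohen–Macaulay of dimension $r(n-1)$. As $m$ is arbitrary, the local criterion shows that $A$ is flat over $\Lambda$. Its closed fibre is Cohen–Macaulay, so $A$ is Cohen–Macaulay. Now apply (2) and the reductions of §2. ∎

### Proof of Theorem A

Keep $m$, $v$ and the $S_j$. By Proposition 6.1, Lemma 7.1(a) and (3), $\bar E_{S_j}/\mathfrak n'^m$ is a nonzero cyclic module over $(A'/\mathfrak n'^m)[[z]]$. We regard it as a quotient ring.

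By (1), $\bar E_{S_j}$ is generated over $\bar R_{S_j}$ by at most $n^{2n}$ elements. So the ranks in Proposition 6.3(b) are bounded as $j$ varies. Lemma 7.2 gives a nonzero quotient $\mathcal D^{(m)}$ of $(A'/\mathfrak n'^m)[[z]]$ that is finite free over $\Lambda'/\mathfrak n'^m\,\hat\otimes\,\Lambda_Q$.

We now let $m$ vary. Fix $\xi=(\xi_1,\dots,\xi_{r(n-1)})$ in $A[[z]]$ lifting a system of parameters of $(A/\mathfrak n)[[z]]$. The ring $\mathcal D^{(m)}/\mathfrak n'$ is Cohen–Macaulay of dimension $r(n-1)$ and is finite over $(A/\mathfrak n)[[z]]$. So it is finite free over $k[[\xi]]$.

By the fibrewise criterion of flatness, $\mathcal D^{(m)}$ is finite free over $(\Lambda'/\mathfrak n'^m)[[\xi]]$. Its rank is at most the length of $A'[[z]]/(\mathfrak n',\xi)$, which does not depend on $m$. A second application of Lemma 7.2 gives a nonzero quotient $\mathcal D^{(\infty)}$ of $A'[[z]]$ that is finite free over $\Lambda'[[\xi]]$.

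Hence $\mathcal D^{(\infty)}[[s_1,s_2]]$ is Cohen–Macaulay and has no $\delta$-torsion. By (2) and Lemma 2.1(a), it is a quotient of $\hat{\mathcal O}_{\mathfrak X_n,0}[[z]]$. The latter ring is a domain, since its associated graded ring is a polynomial ring over $k[\mathfrak X_n]$. Both rings have dimension $(r+1)(n-1)+2$, so they are equal.

Thus $\mathfrak X_n$ is Cohen–Macaulay at the origin. The reductions of §2 complete the proof. ∎

## 8. The centre of the small quantum group

We now work over $\mathbb C$, with $n$ arbitrary. The following lemma is a form of linear Koszul duality. Weights refer to scaling the fibres.

**Lemma 8.1.** *Let $\mathcal B$ be a smooth projective variety of dimension $d$. Let $E\subset\mathcal B\times V$ be a subbundle of a trivial bundle, with annihilator $E^\perp\subset\mathcal B\times V^*$. Assume $H^q(E,\Omega^b)=0$ for $q>b$. Then the weight $a$ part of $H^b(E,\Omega^b)\otimes_{\mathbb C[V]}\mathbb C$ is naturally dual to*
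$$H^{d-a-b}(E^\perp,\Omega^{d+a-b})_a .$$

*Proof.* Regard algebras of differential forms as sheaves of graded-commutative algebras on $\mathcal B$, with zero differential. Symmetric and exterior powers are taken in the graded sense. Put $\Omega=\Omega_{\mathcal B}^\bullet$ and $\mathsf V=V^*\oplus dV^*$.

View local sections $f$ of $E^\perp$ as functions on $\mathcal B\times V$. Let $\mathcal F\subset\Omega\otimes\mathsf V$ be the $\Omega$-submodule generated by all $f$ and $df$. It is locally a free direct summand, and
$$\Omega_E^\bullet={\rm Sym}_\Omega\big((\Omega\otimes\mathsf V)/\mathcal F\big).$$
By the Koszul resolution, ${\rm Tor}_a^{{\rm Sym}\,\mathsf V}(\Omega_E^\bullet,\mathbb C)=\bigwedge_\Omega^a\mathcal F$, and this sheaf has weight $a$. So the weight $a$ part of $\Omega_E^\bullet\otimes^L_{{\rm Sym}\,\mathsf V}\mathbb C$ is $\bigwedge^a_\Omega\mathcal F[a]$.

Its hypercohomology is also computed by a spectral sequence with terms ${\rm Tor}_i^{{\rm Sym}\,\mathsf V}(H^q(E,\Omega^\bullet),\mathbb C)$ in degree $q-i$. In form degree $b$ these terms vanish for $q>b$. So only the corner term $q=b$, $i=0$ contributes to degree $b$. Since also $H^b(E,\Omega^{b-1})=0$, we get
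$$\big(H^b(E,\Omega^b)\otimes_{\mathbb C[V]}\mathbb C\big)_a=H^{a+b}\big(\mathcal B,(\textstyle\bigwedge^a_\Omega\mathcal F)^b\big).$$
Here the last superscript is the form degree. The pairing $\Omega\otimes\Omega\to\Omega^d$ is perfect. By Serre duality, the dual of this space is
$$H^{d-a-b}\big(\mathcal B,(\textstyle\bigwedge^a_\Omega\mathcal F^\vee)^{d-b}\big),\qquad \mathcal F^\vee=\mathcal Hom_\Omega(\mathcal F,\Omega).$$

Define $\mathsf V'=V\oplus dV$ and $\mathcal F'\subset\Omega\otimes\mathsf V'$ in the same way, using sections $g$ of $E$. Pair $\mathsf V$ with $\mathsf V'$ in degree $-1$ by
$$(\xi,dv)=\xi(v),\qquad(d\xi,v)=-\xi(v),\qquad(\xi,v)=(d\xi,dv)=0,$$
and extend over $\Omega$. In dual bases we have $\sum f_ig_i=0$. Hence $(f,g)=(f,dg)=(df,g)=0$ and $(df,dg)=d(\sum f_ig_i)=0$. Comparing ranks, $\mathcal F$ and $\mathcal F'$ are exact annihilators of each other.

So $\mathcal F^\vee$ is $(\Omega\otimes\mathsf V')/\mathcal F'$ with degrees lowered by $1$. This shift exchanges exterior and symmetric powers. Therefore $(\bigwedge^a_\Omega\mathcal F^\vee)^{d-b}=(\Omega_{E^\perp}^{d+a-b})_a$, as required. ∎

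### Proof of Theorem B

Let $\mathfrak g=\mathfrak{sl}_n$, with Cartan subalgebra $\mathfrak t$ and flag variety $\mathcal B$ of dimension $d=\binom n2$. Write $\mathfrak X_n=\mathfrak X\times\mathbb A^2$, where $\mathfrak X$ is the traceless part. Put $M=\mathbb C[\mathfrak X]$, bigraded by the degrees in $(X,x)$ and in $(Y,y)$.

Let $\tilde{\mathfrak g}\subset\mathcal B\times\mathfrak g$ be the Grothendieck–Springer space, with its maps $\mu$ to $\mathfrak g$ and $\nu$ to $\mathfrak t$. Its annihilator is $\tilde{\mathcal N}$. Let $\mathcal K$ be the Koszul complex
$$\mathcal K^{-b}=\textstyle\bigwedge^bT_{\tilde{\mathfrak g}}\otimes{\rm Sym}(\mathfrak g\oplus\mathfrak t),$$
with differential given by $(d\mu,d\nu)$. Identify ${\rm Sym}(\mathfrak g\oplus\mathfrak t)$ with the polynomials in $(Y,y)$.

By theorems of Hotta–Kashiwara and Saito, $R\Gamma(\mathcal K)$ is concentrated in degree $0$, where it is the associated graded of the Harish-Chandra module for its Hodge filtration. Ginzburg [G, Theorem 1.3.3 and §1.4] identifies this bigraded equivariant module with the coordinate ring of the normalization of $\mathfrak X$. By Theorem A, that ring is $M$.

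Now apply $\otimes^L_{{\rm Sym}\,\mathfrak g}\mathbb C$, that is, set $Y=0$. Since $\nu$ is smooth, $\mathcal K$ becomes $\bigoplus_b\bigwedge^bT_\nu[b]$, where $T_\nu$ is the relative tangent bundle. The relative symplectic form has weight $1$ and identifies $T_\nu$ with $\Omega^1_\nu$. We obtain
$$H^q(\tilde{\mathfrak g},\Omega_\nu^b)=0\quad(q>b),\qquad H^b(\tilde{\mathfrak g},\Omega^b_\nu)_a=(M/YM)_{a,b}.$$
The sheaf $\Omega^b_{\tilde{\mathfrak g}}$ is filtered with quotients $\bigwedge^i\mathfrak t^*\otimes\Omega_\nu^{b-i}$. So the same two statements hold with $\Omega^b_{\tilde{\mathfrak g}}$ in place of $\Omega^b_\nu$. Lemma 8.1 now gives an equivariant isomorphism
$$\big(\mathsf z^{\,d-a-b,\ d+a-b}\big)^*\cong\big(M/(X,Y)M\big)_{a,b}.$$

It remains to compute the right side. Write $M=\mathbb C[\mathfrak g^2\times\mathfrak t^2]/J$. Then $M/(X,Y)M=\mathbb C[\mathfrak t^2]/J_0$, where $J_0$ is the image of $J$ under $X=Y=0$. In particular $SL_n$ acts trivially on it. By reductivity, $J_0$ is the image of $J^{SL_n}$.

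Diagonalizable pairs are dense in $\mathfrak X$. So $J^{SL_n}$ is generated by the elements $f(X,Y)-f(x,y)$ with $f\in\mathbb C[\mathfrak g^2]^{SL_n}$. By Weyl's theorem, the restrictions $\sum_ix_i^ay_i^b$ of the functions ${\rm tr}(X^aY^b)$ generate $\mathbb C[\mathfrak t^2]^{S_n}$. Hence $J_0$ is generated by the $S_n$-invariants without constant term, and $M/(X,Y)M=DR_n$.

Setting $i=d-a-b$ and $j=d+a-b$ gives the theorem. ∎
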